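\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.15in]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Tot}{Tot}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\tJ}{\widetilde{J}}

\begin{document}

\title[Vanishing lines in the Adams--Novikov spectral sequence]
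{Vanishing lines in the Adams--Novikov spectral sequence appear after
almost polynomially many pages}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Adams--Novikov spectral sequence, vanishing line, nilpotence theorem}
\subjclass[2020]{55T15, 55P42, 55Q45}

\begin{abstract}
We show that at every prime the Adams--Novikov spectral sequence has a
vanishing line of slope $1/d$ whose page and intercept are at most
$d^{O(\log\log d)}$.  The same bound holds for the exponent in the
nilpotence theorem, and a nonzero element of the $n$--stem has
Adams--Novikov filtration at most $n^{1-c/\log\log n}$ for large $n$.
\end{abstract}

\maketitle

\section{Introduction}\label{sec-intro}

Theorem~\ref{thm-main}, the main result of this paper, bears on two
questions about the Adams--Novikov spectral sequence.

Hopkins, Palmieri and Smith \cite{HPS} proved that having a vanishing
line of a given slope, at some page of a generalized Adams spectral
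sequence, is a generic property.  Together with the thick subcategory
theorem \cite{HS}, this gives the Adams--Novikov spectral sequence of
the sphere a vanishing line of every positive slope, although its
$E_2$--term has none of small slope.  As they point out, genericity
does not tell us the page or the intercept of such a line.  The first
question is how fast these grow as the slope tends to zero.

Let $g_{BP}(n)$ be the largest Adams--Novikov filtration of a nonzero
element in a stem of dimension at most $n$.  The nilpotence theorem of
Devinatz, Hopkins and Smith \cite{DHS} implies that $g_{BP}(n)=o(n)$,
and it is equivalent to a uniform version of that estimate; see
\cite{Hopkins} and \cite[Theorem 3.30]{Mathew}.  The second question is
the true rate of growth.  Hopkins and Smith conjectured that
$g_{BP}(n)=n^{1/2+o(1)}$; see \cite[Conjecture 2.2]{BurklundBig}.  The
best upper bound that we know of in the literature is $o(n)$, with no
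rate.

We fix a prime $p$ and localize everything at $p$.  We write $S$ for
the sphere and $U^k$ for the $k$th smash power of a spectrum or map
$U$.  If $Q$ is a spectrum with a unit $S\to Q$, then a map $U\to S$
\emph{dies in $Q$} if the composite $U\to Q$ is null.

\begin{theorem}\label{thm-main}
There are constants $C,c>0$, depending only on $p$, so that the
following hold for every integer $d\geq 3$.
\begin{itemize}
\item[\textup{(i)}] There is a number $r\leq d^{C\log\log d}$ so that in
the Adams--Novikov spectral sequence of any connective spectrum $X$, we
have $E_r^{s,t}(X)=0$ whenever $s\geq (t-s)/d+r$.
\item[\textup{(ii)}] If $W$ is a finite spectrum of dimension at most
$d$ and $f\colon W\to S$ dies in $MU$, then $f^N$ is null for some
$N\leq d^{C\log\log d}$.
\item[\textup{(iii)}] For all large $n$, we have
$g_{BP}(n)\leq n^{1-c/\log\log n}$.
\end{itemize}
\end{theorem}

\begin{remark}\label{remark-main}
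\begin{itemize}\item[]
\item[(a)] We do not prove the Hopkins--Smith conjecture.  The factor
$\log\log$ is what separates (i) and (ii) from polynomial bounds, and
(iii) from a power saving.
\item[(b)] The proof of the nilpotence theorem descends from $MU$ to
$S$ through Ravenel's spectra $X(k)$, and about $\log d$ of these stages
matter in (ii).  Making each stage effective on its own loses a factor
of about $d$ per stage, which leads to $d^{O(\log d)}$.  We show that
in the block of stages from $X(p^i)$ down to $X(p^{3i/4})$, this factor
is lost only once, and each further stage costs a constant.  There are
about $\log\log d$ blocks.  The tool is an estimate of Artin--Rees type
(Proposition~\ref{prop-step}).  Its hypothesis says that the boundary
of the first odd homotopy class of $X(k)$ is quadratic in the earlier
classes, with coefficients of small dimension.  We verify it in
Section~\ref{sec-ladders}.
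\end{itemize}
\end{remark}

Here are two applications.  Let $A$ be a $(-e)$--connective ring
spectrum, and let $\alpha\in\pi_{d-e}A$ have trivial image in $MU_*A$.
Then $\alpha$ factors through $f\wedge A$, where $f\colon W\to S$ is
the $d$--skeleton of the fiber of $S\to MU$.  So $\alpha^N=0$ with $N$
as in (ii), independently of $A$.  This covers Nishida's theorem
\cite{Nishida}, and self-maps of finite spectra that become null after
smashing with $MU$.

Second, the descent can be stopped after a bounded number of blocks.
Fix $\varepsilon>0$.  It follows from Proposition~\ref{prop-block} that
for $f$ as in (ii) and $k\geq d^{\varepsilon}$, the map $f^N$ dies in
$X(k)$ for some $N$ that is polynomial in $d$.

\section{Extended powers and Adams filtration}\label{sec-powers}

In this section we build a filtered $\E_2$--ring from the squares of
several Adams ideals, and we show that high filtration in this ring
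forces high Adams filtration.  The method is the dimension count of
Burklund \cite{BurklundMoore}, in a simple form of the category of
Patchkoria and Pstr\k{a}gowski \cite{PP}.  The underlying estimate on
extended powers goes back to Bruner \cite{BMMS}.

We work with $\infty$--categories.  We put $H=H\F_p$, and homology has
mod $p$ coefficients.  The $w$th extended power for the operad $\E_r$ is
$D^r_wU=\mathrm{Conf}_w(\mathbf{R}^r)_+\wedge_{\Sigma_w}U^w$.  The
configuration space is equivalent to a finite free $\Sigma_w$--complex
of dimension $(r-1)(w-1)$.  A filtered object is a diagram
$F^0\leftarrow F^1\leftarrow\cdots$, and filtered objects are tensored
by Day convolution.

Let $X(k)$ be the Thom spectrum of $\Omega SU(k)\to BU$.  For $s\geq0$
put
\[
X_s=X(p^{s+1}-1),\qquad J_s=\mathrm{fib}(S\to X_s),\qquad
a_s=2p^{s+1}-3.
\]
These form a sequence of $\E_2$--rings with colimit $MU$.  We use the
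following facts.
\begin{itemize}
\item[(X1)] $X_s$ is a wedge of even suspensions of $T(s)$, where
$BP_*T(s)=BP_*[t_1,\dots,t_s]$ and $T(0)=S$.  For $k'\leq k$, the
$X(k)$--module $X(k)\wedge X(k')$ is free on the monomials in
$b_1,\dots,b_{k'-1}$.  See \cite[Section 6.5]{Green}.
\item[(X2)] The bottom cell of $MU/X_s$ has dimension $a_s+1$.  It is
attached by a generator $\chi_s$ of $\pi_{a_s}X_s\cong\Z/p$.
\item[(X3)] Map the free $\E_2$--ring $\Lambda_0$ on $S^{a_s}$ to $X_s$
by a generator of $\pi_{a_s}X_s$, and to $S$ by zero.  Then
$X_s\wedge_{\Lambda_0}S$ is the $\E_1$--algebra over $X_s$ obtained by
killing the generator \cite{HL}, and this is $X(p^{s+1})$
\cite[Theorem 2]{Beardsley}.  It receives a unital map from $X_{s+1}$,
through $T(s+1)$.
\end{itemize}

Let $\cP$ be the category of additive presheaves of spectra on countable
spectra, with Day convolution and unit $\one$.  An object of $\cP$ is
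\emph{connective} if its values are.  Put $\nu X=\tau_{\geq0}F(-,X)$, so
that $\map(\nu X,N)=N(X)$.  The functor $\nu$ is additive and symmetric
monoidal, and there is a symmetric monoidal, colimit preserving
\emph{realization} functor from $\cP$ to spectra which sends $\nu X$ to
$X$.  Let $\tJ_s$ be the fiber of $\one\to\nu X_s$.

\begin{definition}
For $U\in\cP$, we write $\dim_sU\leq k$ if $\map(U,N)$ is
$(-k)$--connective for every connective $\nu X_s$--module $N$.
\end{definition}

\begin{lemma}\label{lemma-dim}
\begin{itemize}\item[]
\item[\textup{(a)}] The condition $\dim_s\leq k$ passes to sums, to
retracts, and to objects with an exhaustive increasing filtration whose
quotients satisfy it.
\item[\textup{(b)}] $\dim_s(U\otimes U')\leq\dim_sU+\dim_sU'$ and
$\dim_sD^r_wU\leq w\dim_sU+(r-1)(w-1)$.
\item[\textup{(c)}] $\dim_s\nu X\leq0$.  If $s''\leq s'\leq s$, then
$\dim_s\tJ_{s'}\leq-1$ and $\dim_s(\tJ_{s'}^2/\tJ_{s''}^2)\leq-2$.
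\item[\textup{(d)}] Let $M_r\geq1$, and let $s$ be one of finitely many
indices $s_r$.  If $\dim_sU\leq-\sum M_r$, then every map
$U\to\nu X\otimes\bigotimes_r\one/\tJ_{s_r}^{M_r}$ is null.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Products of $(-k)$--connective spectra are $(-k)$--connective, and
so is the limit of a tower built from $(-k)$--connective fibers.

(b) The module $\mathrm{Hom}(\nu X,N)=N(X\wedge-)$ is connective when
$N$ is.  Hence $\mathrm{Hom}(U',N)$ is $(-\dim_sU')$--connective, which
gives the first inequality.  For the second, filter by the cells of the
configuration space.

(c) The first claim is clear.  The dimension of $U$ depends only on the
module $\nu X_s\otimes U$.  By (X1), the maps
$\one\to\nu X_{s''}\to\nu X_{s'}$ become split monomorphisms of
$\nu X_s$--modules.  So $\Sigma\tJ_{s'}$ becomes a retract of
$\nu X_{s'}$, and $\tJ_{s'}^2/\tJ_{s''}^2$ becomes a retract of
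$\tJ_{s'}^2$.

(d) The object $\one/\tJ_s^M$ has a filtration with quotients
$\nu X_s\otimes\tJ_s^j$ for $j<M$, and $\Sigma\tJ_s$ is connective.  So
the target is a finite extension of connective $\nu X_s$--modules, each
desuspended fewer than $\sum M_r$ times.
\end{proof}

Now fix integers
\[
i=s_0>s_1>\dots>s_q\geq0,\qquad 1\leq\omega_0\leq\dots\leq\omega_q.
\]
Define a filtered spectrum $\cE$ as follows.  We put $F^0\cE=S$.  For
$1\leq t\leq\omega_q$ we put $F^t\cE=J_{s_r}^2$, where $r$ is least with
$t\leq\omega_r$, and for $t>\omega_q$ we put $F^t\cE=0$.  Let $\cS$ be
the free filtered $\E_2$--ring on the unital object $S\to\cE$, so that
$F^0\cS=S$.  Give $X_i$ the filtration with $F^1=0$.  The projection
$\gr^0\cE=S/J_i^2\to X_i$ induces an $\E_2$--map $\cS\to X_i$.  Let $\fb$
be its fiber, and let $\fb^j$ be the $j$th tensor power of $\fb$ over
$\cS$.

\begin{proposition}\label{prop-ring}
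Given $M_0,\dots,M_q\geq1$, put $M_r^*=\sum_{u\geq r}M_u$ and
$D=\sum_r\omega_rM_r^*$.  Then there is a unital map
\[
(F^0/F^D)(\cS/\fb^D)\longrightarrow\bigwedge_{r=0}^qS/J_{s_r}^{M_r}.
\]
\end{proposition}

\begin{proof}
Make the same constructions in $\cP$, starting from the $\tJ_{s_r}$, and
mark them with tildes.  Put
$\widetilde Q_r=\bigotimes_{u\geq r}\one/\tJ_{s_u}^{M_u}$.  It suffices
to show that the fiber of
$\one\to(F^0/F^D)(\widetilde\cS/\tilde\fb^D)$ dies in $\widetilde Q_0$.

Refine the filtration of $\widetilde\cE$ to one indexed by tuples
$k=(k_0,\dots,k_q)$ of natural numbers, by placing $\tJ_{s_r}^2$ in
filtration $(1,\dots,1,0,\dots,0)$, with the last $1$ in position $r$.
Then $\widetilde\cS$ is filtered by tuples too.  Let $U_r$ be the
colimit of $F^k\widetilde\cS$ over those $k$ for which $k_u\geq M_u^*$
for some $u\geq r$, so that $U_{q+1}=0$.  The original filtration is by
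$\sum(\omega_r-\omega_{r-1})k_r$, where $\omega_{-1}=0$.  Hence
$F^D\widetilde\cS\to\one$ factors through $U_0$.

To study $U_r/U_{r+1}$ we may forget the indices $k_0,\dots,k_{r-1}$.
The free $\E_2$--algebra on a unital object $\widetilde\cE$ has an
increasing filtration with quotients $D^2_w(\widetilde\cE/\one)$.  So
the graded piece of $\widetilde\cS/\one$ in degree $(k_r,\dots,k_q)$ is
built from summands of
\[
D^2_w\Bigl(\Sigma\tJ_{s_r}^2\oplus
\bigoplus_{u\geq r}\tJ_{s_u}^2/\tJ_{s_{u+1}}^2\Bigr),\qquad w\geq1,
\]
in which $k_r$ of the factors come from the large sum.  Here
$\tJ_{s_{q+1}}$ means $0$.  By Lemma~\ref{lemma-dim}, this piece
satisfies
\begin{equation}\label{eqn-count}
\dim_{s_r}\leq-(w-k_r)-2k_r+(w-1)=-k_r-1.
\end{equation}
The pieces occurring in $U_r/U_{r+1}$ have $k_r\geq M_r^*$.  By
Lemma~\ref{lemma-dim}(d) and descending induction on $r$, the object
$U_r$ dies in $\widetilde Q_r$.  So $F^D\widetilde\cS$ dies in
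$\widetilde Q_0$.

The quotient of the fiber in question by $F^D\widetilde\cS$ is
$(F^0/F^D)\tilde\fb^D$.  By \eqref{eqn-count} with $r=0$, we have
$\dim_i\gr(\widetilde\cS/\one)\leq-1$.  The same bound holds for
$\gr\tilde\fb$, which is an extension of this object by $\tJ_i$.  The
bar construction now shows that $\dim_i\gr\tilde\fb^D\leq-D\leq-M_0^*$.
Another application of Lemma~\ref{lemma-dim}(d) finishes the proof.
\end{proof}

\section{Free $\E_2$--algebras on filtered spectra}\label{sec-free}

In this section we compare the powers of $J_{i+1}$ with those of the
earlier ideals.  As in \cite{Nishida} and \cite{DHS}, the source of
nilpotence is that certain extended powers approximate
Eilenberg--MacLane spectra.  We show that this persists in a filtered
deformation, with a loss that is only additive in the order of the
deformation.

Let $a$ be odd, and let $Y$ be a finite filtered spectrum satisfying
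\begin{itemize}
\item[$(*)$] $\gr^0Y=S^a$, the map $H_aF^0Y\to H_aS^a$ is onto, and for
$t\geq1$ the cells of $\gr^tY$ have dimensions between $\max(1,a+1-t)$
and $a$.
\end{itemize}
Let $\Lambda=\bigvee_wD^2_wY$ be the free $\E_2$--ring on $Y$.  It is
filtered, and it is graded by the \emph{weight} $w$.  Let $\fa$ be its
augmentation ideal, and let $\fa^N$ be the $N$th tensor power of $\fa$
over $\Lambda$.  For the rest of the paper, $g\colon G\to S$ is a map
that is zero in homology, where $G$ is a connective finite spectrum of
dimension at most $d$.

\begin{lemma}\label{lemma-free}
Let $D,k\geq1$ and $N=D+k(d+4)$.  Let $Z$ be the quotient of $\Lambda$
by $F^D\Lambda$ and by the weights greater than $p^k$.  Then the map of
filtered graded $\Lambda$--modules $G^k\wedge\Lambda\to Z$ given by
$g^k$ factors through $G^k\wedge\Lambda/\fa^N$.
\end{lemma}

\begin{proof}
A class or cell of dimension $n$ and weight $w$ has \emph{reduced
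degree} $n-(a+1)w$.

\emph{Step 1: homology.}  Put $\Lambda_0=\gr^0\Lambda$, the free
$\E_2$--ring on $S^a$.  By \cite{CLM}, if $p$ is odd then
\[
H_*\Lambda_0=E(x_0,x_1,\dots)\otimes\F_p[\phi_0,\phi_1,\dots],
\]
where $x_j$ has weight $p^j$ and reduced degree $-1$, and $\phi_j$ has
weight $p^{j+1}$ and reduced degree $-2$.  If $p=2$, there are no $x_j$,
and $\phi_j$ has weight $2^j$ and reduced degree $-1$.  Let $\fn_j$ be
the ideal generated by the $x_u$ and $\phi_u$ with $u<j$.  For reasons
of weight and degree, $\fn_j$ is a subcomodule over the dual Steenrod
algebra $A_*$, and $\phi_j$ is primitive modulo $\fn_j$.

The comodule algebra $L_j=(H_*\Lambda_0/\fn_j)[\phi_j^{-1}]$ is
injective.  Indeed, the loop of the $p^j$th James--Hopf map identifies
$H_*\Lambda_0/\fn_j$ with $H_*\Omega^2S^{(a+1)p^j+1}$, so we may assume
that $j=0$.  Then $\phi_0$ is spherical and $p\phi_0^2=0$ in homotopy.
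So $\Lambda_0[\phi_0^{-1}]$ is an $\E_2$--ring in which $p=0$, and it is
an $H$--algebra by the theorem of Hopkins and Mahowald
\cite[Theorem 4.18]{MNN}.  It follows that the unit of $L_j$ extends to
a comodule map $A_*\to L_j$.  Therefore any $L_j$--module $M$ in
comodules is a retract of $A_*\otimes M$, and so is injective.

Also by \cite{CLM}, $H_*\gr\Lambda$ is a free graded commutative algebra
over $H_*\Lambda_0$.  Its generators are the iterated top operations,
with Bocksteins if $p$ is odd, on the basic Lie words having a letter of
positive filtration.  A bracket raises reduced degree by $1$, and an
operation takes reduced degree $e$ to at least $pe$.  So by $(*)$,
$H_*\gr^t\Lambda$ is free over $H_*\Lambda_0$ on classes of nonnegative
weight and of reduced degree at least $-t$.

\emph{Step 2: inverting $\phi_j$.}  By $(*)$, the map
$H_*F^0\Lambda\to H_*\Lambda_0$ is onto.  Lift each $\phi_j$, and let
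$\fm_j$ be the preimage of $\fn_j$.  Call a filtered graded
$\Lambda$--module $U$ \emph{$j$--torsion} if $F^tU=0$ for $t\geq D$ and
$\phi_0,\dots,\phi_{j-1}$ act locally nilpotently on $H_*U$.  Then each
element of $H_*U$ is killed by a power of $\fm_j$.  Let $\Lambda_j^q$ be
obtained from $H^{q+1}\wedge\Lambda$ by inverting the $q+1$ images of
$\phi_j$.  This is a cosimplicial ring, and we put
\[
U[\phi_j^{-1}]=\Tot(\Lambda_j^\bullet\wedge_\Lambda U).
\]

Suppose that $U$ is $j$--torsion.  The images of $\phi_j$ differ by
elements that act locally nilpotently, so the homotopy of
$\Lambda_j^\bullet\wedge_\Lambda U$ is the cobar complex of the comodule
$M=(H_*U)[\phi_j^{-1}]$.  Filter $M$ by the annihilators of the powers
of $\fm_j$.  The quotients are $L_j$--modules, so $M$ is injective.
Hence $\pi_*U[\phi_j^{-1}]$ is the space of primitives of $M$.  This
injects into the homotopy of the $H$--module
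$\Lambda_j^0\wedge_\Lambda U$.  So in each weight and filtration,
$U[\phi_j^{-1}]$ is a wedge of suspensions of $H$.  Its homology is $M$,
since a map of injective comodules that is bijective on primitives is an
isomorphism.

\emph{Step 3: connectivity.}  Put $U_0=\Lambda/F^D\Lambda$, and let
$U_{j+1}$ be the fiber of $U_j\to U_j[\phi_j^{-1}]$.  By induction $U_j$
is $j$--torsion, and for $t<D$ we have
\[
H_*\gr^tU_j=\Sigma^{-j}(H_*\gr^t\Lambda)/
(\phi_0^\infty,\dots,\phi_{j-1}^\infty).
\]
Write $e$ for reduced degree, and choose $\mu_j\in(0,p^{-j}]$ so that
$e+\mu_jw$ vanishes on $\phi_j$.  This function is nonnegative on
$\phi_u^{-1}$ for $u<j$, and on $\phi_u$ and $x_u$ for $u>j$.  It is at
least $-1$ on $x_0,\dots,x_j$.  So $H_*\gr^tU_j$ and its localization at
$\phi_j$ are concentrated in the region
\[
e\geq-\mu_jw-t-2j-1.
\]
In particular the Eilenberg--MacLane spectra $U_j[\phi_j^{-1}]$ are
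bounded below in each weight and filtration, and hence so are the $U_j$.
By the Hurewicz theorem, in weights at most $p^k$ each $F^tU_k$ has
homotopy only in reduced degrees at least $-D-2k-1$.

\emph{Step 4: conclusion.}  Since $g$ is zero in cohomology, smashing
with $g$ kills any map to a wedge of suspensions of $H$.  So by
induction $g^j\colon G^j\to F^0U_0$ lifts to $F^0U_j$.  Thus
$G^k\wedge\Lambda\to Z$ factors through the quotient $U$ of $U_k$ by the
weights greater than $p^k$.

We have $S\wedge_\Lambda S=\bigvee_w(\Sigma Y)^w$.  So $\fa$ is built
from free $\Lambda$--modules on cells of reduced degree at most $-1$,
with finitely many in each weight.  Hence $G^k\wedge\fa^N$ is built in
the same way from cells of reduced degree at most $kd-N=-D-4k$.  By Step
3, every map $G^k\wedge\fa^N\to U$ is null.
\end{proof}

\begin{proposition}\label{prop-step}
Let $\cE$, $M_r$ and $D$ be as in Proposition~\ref{prop-ring}, and let
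$R=X_b$ with $b\leq i$.  Let $Y$ satisfy $(*)$ with $a=a_i$.  Suppose
that there is a filtered map $Y\to R\wedge\cE$ for which the composite
\[
S^a=\gr^0Y\to R\wedge S/J_i^2\to R\wedge X_i
\]
is a unit multiple of $1\wedge\chi_i$.  If $k\geq1$ and $n\leq p^k$,
then the map
\[
G^k\wedge J_{i+1}^{3D+k(d+4)}\to S
\quad\text{dies in}\quad
\tau_{\leq n}\Bigl(R\wedge\bigwedge_rS/J_{s_r}^{M_r}\Bigr).
\]
\end{proposition}

\begin{proof}
The given map induces a map of filtered $\E_2$--rings
$\Lambda\to R\wedge\cS$.  For a filtered graded $\Lambda$--module $U$,
forget the grading and put
\[
\Phi(U)=(F^0/F^D)\bigl((R\wedge\cS/\fb^D)\wedge_\Lambda U\bigr).
\]
All the associated graded objects here are connective, and $\gr\Lambda$
is $w$--connective in weight $w$.  So $\Phi(\Lambda)\to\Phi(Z)$ is an
equivalence after applying $\tau_{\leq n}$.  By
Proposition~\ref{prop-ring}, there is a unital map from $\Phi(\Lambda)$
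to $R\wedge\bigwedge_rS/J_{s_r}^{M_r}$.  By Lemma~\ref{lemma-free},
$g^k\colon G^k\to\Phi(Z)$ extends over $G^k\wedge T$, where
$T=\Phi(\Lambda/\fa^N)$.  It therefore suffices to show that
$J_{i+1}^{2D+N}$ dies in $T$.

The spectrum $T$ has three compatible filtrations: by $F$, by the powers
of $\fb$, and by the powers of $\fa$.  Their total filtration has length
at most $2D+N$, and its quotients are wedges of spectra
\begin{equation}\label{eqn-piece}
\gr^t\bigl((R\wedge\fb^j/\fb^{j+1})\wedge_\Lambda\fa^u/\fa^{u+1}\bigr).
\end{equation}
Here $\Lambda$ acts on the first factor through $R\wedge X_i$, and on
the second through $S$.  So the term in parentheses is a module over the
filtered $\E_1$--ring $(R\wedge X_i)\wedge_\Lambda S$.  Hence
\eqref{eqn-piece} is a module over $\gr^0$ of this ring, which is
$R\wedge(X_i\wedge_{\Lambda_0}S)$.  By (X3), it follows that
\eqref{eqn-piece} is a retract of its smash product with $X_{i+1}$.  A
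map of $X_{i+1}$--based Adams filtration $2D+N$ into a $(2D+N)$--fold
extension of such spectra is null.
\end{proof}

\section{Ladders}\label{sec-ladders}

In this section we construct the maps $Y\to R\wedge\cE$ needed in
Proposition~\ref{prop-step}.  The reason to expect them is algebraic.
Modulo $t_1,\dots,t_b$, with $b\geq i/2$, the class $t_{i+1}$ is
primitive except for carries, as in the addition of Witt vectors.  A
carry across $h$ places has a coefficient of dimension about $2p^h$.  We
need the corresponding statement in homotopy, and we get it by applying
a power operation to a class that exists only modulo filtration four.

Let $R=X_b$.  The classes $v_0=p,v_1,\dots,v_b$ of $\pi_*BP$ map to
$\pi_*MU$ and lift uniquely to $\pi_*R$.  For $h\leq b$, let $R/I_h$ be
the $R$--module $R/v_0\wedge_R\dots\wedge_RR/v_{h-1}$.  Its
$BP$--homology is $BP_*R/I_h$.  By (X2), the group
$\pi_{a_s}(X_s/I_h)\cong\Z/p$ is generated by $\chi_s$.  We interpret
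$S/J_{-\infty}^2$ as $S$.

\begin{definition}
Let $b\leq s$.  A \emph{ladder for $s$ over $R=X_b$} consists of
\emph{rungs} $(d_r,h_r)$, with
\[
0\leq d_0<\dots<d_q\leq s,\qquad d_{q+1}=\infty,\qquad
0\leq h_0\leq\dots\leq h_{q+1}\leq b,
\]
together with classes
$\xi_r\in\pi_{a_s}(R/I_{h_r}\wedge S/J_{s-d_r}^2)$.  We allow $q=-1$.
We require that
\begin{itemize}
\item $\xi_r$ and $\xi_{r+1}$ have the same image in
$\pi_{a_s}(R/I_{h_{r+1}}\wedge S/J_{s-d_r}^2)$; and
\item $\xi_{q+1}$ maps to a generator of $\pi_{a_s}(X_s/I_{h_{q+1}})$.
\end{itemize}
\end{definition}

A ladder over $X_b$ gives one over $X_c$ whenever $b\leq c\leq s$.  The
goal of this section is the following.

\begin{proposition}\label{prop-ladder}
If $i\geq200$ and $3i/4\leq b\leq i$, or if $b=i$, then there is a
ladder for $i$ over $X_b$ with $d_0=h_0=0$ and $h_{r+1}\leq300(d_r+1)$
for $0\leq r\leq q$.
\end{proposition}

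We begin with three lemmas.  Let $V_n$ be the $n$--skeleton of a minimal
cell structure on $H$.

\begin{lemma}\label{lemma-skeleta}
There are unital maps of the following kinds, compatible as $h$ varies:
\begin{itemize}
\item[\textup{(a)}] $R$--module maps $R/I_h\to R\wedge V_{2p^h-2}$, for
$0\leq h\leq b$;
\item[\textup{(b)}] maps $V_{2p^h-3}\to R/I_h$, for $1\leq h\leq b$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Each $v_k$ vanishes in the $R$--algebra $R\wedge H$, so there is a
unital map $R/I_b\to R\wedge H$.  The subcomplex $R/I_h$ has $R$--cells
of dimension at most $2p^h-2$.  Apply cellular approximation.

(b) Through dimension $2p^h-3$, the spectrum $R/I_h$ agrees with
$MU/I_h$, and hence with a wedge of suspensions of $H$.  The inclusions
among the $V_n$ are surjective in cohomology, so the maps can be chosen
by induction on $h$.
\end{proof}

By (a) and duality, a ladder for $s$ gives a map of towers
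\begin{equation}\label{eqn-tower}
Y_r=F(V_{2p^{h_r}-2},S^{a_s})\longrightarrow R\wedge S/J_{s-d_r}^2.
\end{equation}
The spectrum $Y_r$ has cells in dimensions from $a_s-2p^{h_r}+2$ to
$a_s$.  The maps $Y_{r+1}\to Y_r$ are surjective in homology.

\begin{lemma}\label{lemma-leak}
Let $w=p^l$.  There are maps in $\cP$
\[
D^5_w(\nu X_b\otimes\one/\tJ_s^2)\longrightarrow
\nu X_{b+l+1}\otimes\one/\tJ_{s+l+1}^2,
\]
compatible as $s$ varies, including $s=-\infty$.  The resulting map
$D^5_wX_b\to X_{b+l+1}$ lies over the structure map $D^5_wMU\to MU$.
\end{lemma}

\begin{proof}
Block sum makes the Thom spectrum $X(V)$ of $\Omega SU(V)$ a lax
symmetric monoidal functor of the complex inner product space $V$, with
colimit $MU$.  Let $\rho$ be the complex permutation bundle on
$B=\mathrm{Conf}_w(\mathbf{R}^5)/\Sigma_w$, and put $k_s=p^{s+1}-1$.  We
have $k_{s+l+1}\geq wk_s+2w$, and $B$ is equivalent to a complex of
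dimension less than $4w$.  So by induction on $s$ there are compatible
embeddings of $k_s\rho$ in the trivial bundle of rank $k_{s+l+1}$.  They
give unital maps $X_s^w\to X_{s+l+1}$ parametrized by $B$, compatible in
$s$ and lying over $MU$.  Finally, $\one/\tJ_s^2$ is the value at
$E=X_s$ of the lax symmetric monoidal functor
$E\mapsto\nu E\times_{\nu E\otimes\nu E}\nu E$ on unital spectra.
\end{proof}

We write $\Ext(X)$ for $\Ext_{BP_*BP}(BP_*,BP_*X)$, and $\Gamma(m+1)$
for $BP_*BP/(t_1,\dots,t_m)$.  By change of rings, the cohomology of the
comodule $BP_*T(m)/I_h$ is that of the Hopf algebroid
$\Gamma(m+1)/I_h$.  For $h\geq1$, the formulas of
\cite[Section 4.3]{Green} have two consequences in $\Gamma(m+1)/I_h$.
\begin{itemize}
\item[(B1)] The invariants of $BP_*/I_h$ are $\F_p[v_h,\dots,v_{m+h}]$.
Indeed, these generators are invariant, and for $k>m+h$ the variable
$t_{k-h}$ occurs in $\eta_R(v_k)$ but in no earlier $\eta_R(v_{k'})$.
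\item[(B2)] For $k\leq2m+1$, the reduced coproduct of $t_k$ involves
only the $t_{k'}$ with $k'\leq k-h$.  Indeed, in this range
$\sum^F\Delta t_k=\sum^Ft_k\otimes1+_F\sum^F1\otimes t_k$, with sums
over $k>m$.  The formal group law is additive below degree $p^h$, so in
adding $p$--typical curves every carry moves at least $h$ places.
\end{itemize}

The next lemma uses a permanent cycle in the Thom spectrum $y(b)$ over
$\Omega J_{p^b-1}S^2$, of the kind studied by Mahowald, Ravenel and
Shick \cite{MRS}.  This is an $\E_1$--ring with
$BP_*y(b)=BP_*T(b)/I_b$.

\begin{lemma}\label{lemma-start}
If $b\leq s\leq2b-3$, then there is a ladder for $s$ over $R=X_b$ with
the single rung $(\infty,b)$, whose class is detected by $[t_{s+1}]$.
\end{lemma}

\begin{proof}
By (B2), $[t_{s+1}]$ is a cocycle in the cobar complex of
$\Gamma(b+1)/I_b$, which computes $\Ext(y(b))$.  A differential on it
would land in an even filtration $f\geq4$, with half the internal degree
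equal to $p^{s+1}-2+f/2$.  Each generator $v_k$ or $t_k$ has half-degree
at least $p^b-1$ and congruent to $-1$ modulo $p^b$.  So a monomial with
$u\geq f$ factors in this degree satisfies
\[
u-2+f/2\equiv0\pmod{p^b},\qquad u(p^b-1)\leq p^{s+1}+u/2.
\]
The first relation gives $u\geq2p^b/3$, and then the second contradicts
$s+1\leq2b-2$.  So $[t_{s+1}]$ detects a class in $\pi_{a_s}y(b)$.

The classes $t_1,\dots,t_b\in MU_*y(b)$ lift to $\pi_*(R\wedge y(b))$,
and $v_0,\dots,v_{b-1}$ vanish there.  Multiplying by the monomials
$t^E$ gives a map $\bigvee_E\Sigma^{|t^E|}R/I_b\to R\wedge y(b)$.  It is
an equivalence, as one sees after applying $MU\wedge_R-$.  Projection to
the bottom summand gives a map $y(b)\to R/I_b$.  The induced map
$MU_*y(b)\to MU_*/I_b$ is the augmentation, so in $BP$--homology it is
the standard inclusion $BP_*T(b)/I_b\to BP_*R/I_b$.  The image of our
class is therefore detected by $[t_{s+1}]$, and it remains nonzero in
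$\pi_{a_s}(X_s/I_b)$.
\end{proof}

The main step adds a rung to a ladder.

\begin{lemma}\label{lemma-rung}
Let $l\geq1$ and $s\leq2b$.  Suppose given a ladder for $s$ over $X_b$
whose first rung satisfies $d_0\geq l+2$ and $h_0\geq l+2$.  Put $c=b$
if it is the ladder of Lemma~\ref{lemma-start}, and $c=b+h_0$ otherwise.
If $c\leq s-l-1$, then there is a ladder for $s+l$ over $X_{c+l+1}$
whose rungs are $(l,2l+3)$ and the pairs $(d_r-1,h_r+l+1)$.
\end{lemma}

\begin{proof}
Put $a=a_s$, $s'=s-l-1$, $h=l+2$ and $R=X_c$.  Write $\overline E$ for
$E/S$.

\emph{Step 1: algebra.}  We work in internal degrees at most
$a+1=|t_{s+1}|$, and we let $h\leq h'\leq b$.  By (B1) and (B2),
$\Gamma(s'+1)/I_{h'}$ is a Hopf algebra with primitive generators $t_k$
in these degrees.  So its $\Ext^0$ is $BP_*/I_{h'}$, and its $\Ext^1$ is
free on the classes $[t_k^{p^j}]$ with $k>s'$.  By (X1), it follows that
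\begin{equation}\label{eqn-ext0}
\Ext^0(R/I_h\wedge X_{s'}\wedge\overline{X_{s'}})\longrightarrow
\Ext^0(R/I_{h_0}\wedge X_{s'}\wedge\overline{X_{s'}})
\end{equation}
is onto.

For $b\leq m\leq s'$, consider the kernel of the Amitsur differential
\[
K(m,h')=\ker\bigl(\Ext^1(X_m/I_{h'}\wedge X_{s'})\to
\Ext^1(X_m/I_{h'}\wedge X_{s'}\wedge\overline{X_{s'}})\bigr).
\]
The comodule algebras $BP_*T(s')$ and $BP_*(T(m)\wedge X_{s'})$ map to
each other under $BP_*T(m)$, so their Amitsur complexes are homotopy
equivalent.  Thus the analogue of $K(m,h')$ for $T(m)$ is the term
$E_2^{0,1}$ of the Cartan--Eilenberg spectral sequence for
$\Gamma(m+1)\to\Gamma(s'+1)$.  This term is the group of primitives in
$\Ext^1_{\Gamma(s'+1)}(BP_*/I_{h'})$ for the coaction of
$t_{m+1},\dots,t_{s'}$.  By (B2), the reduced coproduct of $t_k$ in
$\Gamma(m+1)/I_{h'}$ involves only these variables when $k\leq s+1$.  So
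the classes $[t_k^{p^j}]$ are primitive.  We conclude that $K(m,h')$ is
the free $\Ext^0(X_m/I_{h'})$--module on these classes, naturally in $m$
and $h'$.

The class $\xi_0$ maps to $\pi_a(X_b/I_{h_0}\wedge S/J_{s'}^2)$, so it
determines an element of $K(b,h_0)$.  We claim that its image in
$K(c,h_0)$ lifts to $K(c,h)$.  For the ladder of
Lemma~\ref{lemma-start}, the element is $[t_{s+1}]$ and the claim is
clear.  In general, (B1) shows that $\Ext^0(X_b/I_{h_0})$ is generated
by $\Ext^0(X_b)$ and the $v_k$ with $k\leq b+h_0$, and all of these come
from $\Ext^0(X_c)$.

\emph{Step 2: lifting modulo filtration four.}  Let $E$ be $X_s$ or
$MU$.  Filter $S/J_{s'}^2$ by the smash product of its two-step
filtration with the $E$--based Adams tower of $S$, and let $B_E$ be the
quotient by filtration four.  The fiber of $B_{X_s}\to B_{MU}$ is
$(a+2)$--connective, so the two choices give the same group
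$\pi_a(R/I_{h'}\wedge B_E)$.

The spectral sequence of $R/I_{h'}\wedge B_{MU}$ has as its $E_1$--term
the total complex of the groups
\[
\pi_*(R/I_{h'}\wedge X_{s'}\wedge\overline{X_{s'}}{}^{u}\wedge
MU\wedge\overline{MU}{}^{v}),\qquad u\leq1,\quad u+v\leq3.
\]
These are even, and they map onto the corresponding groups for larger
$h'$.  Since $a$ is odd, only filtrations $1$ and $3$ contribute to
$\pi_a$.  All of $E_2^1$ survives, because $d_2$ vanishes by parity and
$d_3$ has no target.  Moreover $E_2^1$ is an extension of $K(c,h')$ by a
quotient of
$\Ext^0(R/I_{h'}\wedge X_{s'}\wedge\overline{X_{s'}})$.  So by
\eqref{eqn-ext0} and the claim in Step 1, the image of $\xi_0$ in
$\pi_a(R/I_{h_0}\wedge B_{X_s})$ lifts to a class
\[
\xi_{-1}\in\pi_a(R/I_h\wedge B_{X_s}).
\]

Put $h_{-1}=h$ and $d_{-1}=l+1$.  Put $A_r=R\wedge S/J_{s-d_r}^2$ for
$r\geq-1$, and $\overline A=R\wedge B_{X_s}$.  As in \eqref{eqn-tower},
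our classes give a map from the tower of the $Y_r$ to the tower
$A_{q+1}\to\dots\to A_0\to\overline A$.

\emph{Step 3: the power operation.}  Put $w=p^l$, $R'=X_{c+l+1}$ and
$A'_r=R'\wedge S/J_{s-d_r+l+1}^2$.  Let $P=\Sigma D^5_w\Sigma^{-1}$,
which has a natural map to $D^5_w$.  Lemma~\ref{lemma-leak} gives
compatible maps $P(A_r)\to D^5_wA_r\to A'_r$.  We claim that
$P(A_{-1})\to A'_{-1}=R'\wedge S/J_s^2$ extends over $P(\overline A)$.

Let $\Psi$ be the fiber of $A_{-1}\to\overline A$.  It is the
realization of an object $\widetilde\Psi$ over
$\nu R\otimes\one/\tJ_{s'}^2$, which is an extension of the two objects
\[
\nu R\otimes\nu X_{s'}\otimes\tJ_s^4\qquad\text{and}\qquad
\nu R\otimes\nu X_{s'}\otimes\tJ_{s'}\otimes\tJ_s^3.
\]
So $\dim_sD^5_w\widetilde\Psi\leq-4w+4(w-1)=-4$.  By
Lemma~\ref{lemma-dim}(d), the map $D^5_wA_{-1}\to A'_{-1}$ extends over
the cofiber of $D^5_w\Psi\to D^5_wA_{-1}$.  The null-homotopy of
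$\Sigma^{-1}\overline A\to\Psi\to A_{-1}$ gives a map from
$P(\overline A)$ to this cofiber, compatible with
$P(A_{-1})\to D^5_wA_{-1}$.  This proves the claim.

We now have a map of towers $P(Y_r)\to A'_r$ for $-1\leq r\leq q+1$.
The spectrum $P(Y_r)$ has dimension at most $a'=w(a+3)-3=a_{s+l}$.  Its
cells lie at most $w(2p^{h_r}+2)-4\leq2p^{h_r+l+1}-3$ dimensions below
$a'$.  Let $\iota$ generate $H_aY_{q+1}$.  Applying the top
$\E_5$--operation $l$ times to $\Sigma^{-1}\iota$ gives a class
$\theta\in H_{a'}P(Y_{q+1})$.  Regard $\theta$ as a map
$F(P(Y_{q+1}),S^{a'})\to H$.  Cellular approximation and
Lemma~\ref{lemma-skeleta}(b) give compatible maps
\[
F(P(Y_r),S^{a'})\longrightarrow V_{2p^{h_r+l+1}-3}\longrightarrow
R'/I_{h_r+l+1}.
\]
By duality and the action of $R'$, we get compatible classes $\xi'_r$
with the stated rungs.

\emph{Step 4: the last class is a generator.}  Since $\xi_{q+1}$ maps
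to a generator, $Y_{q+1}\to R$ lifts to $\Sigma^{-1}MU/R$ in such a way
that $\iota$ goes to the image of an indecomposable class
$z\in H_{a+1}MU$.  The map $P(R)\to R'$ lies over $P(MU)\to MU$.  So
$P(Y_{q+1})\to R'$ lifts to $\Sigma^{-1}MU/R'$.  By the stability of
Dyer--Lashof operations, this lift sends $\theta$ to the image of the
$l$--fold iterate on $z$ of the operation
$H_{2j}MU\to H_{2(j+1)p-2}MU$.  This operation preserves decomposables,
and by Kochman's formula \cite{Kochman} it sends $b_j$ to
$\pm b_{(j+1)p-1}$ modulo decomposables.  Hence $\theta$ maps to a
generator of $H_{a'}(\Sigma^{-1}MU/X_{s+l})$.  By (X2), $\xi'_{q+1}$
maps to a unit multiple of $\chi_{s+l}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-ladder}]
If $b=i$, use the class $\chi_i$ and the rungs $(0,0)$ and $(\infty,0)$.

Otherwise, choose $U\geq1$ with $i/200<2^U\leq i/100$.  Start with the
ladder of Lemma~\ref{lemma-start} for $s=i-(2+4+\dots+2^U)$ over
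$X_{\lceil3i/5\rceil}$, and apply Lemma~\ref{lemma-rung} with
$l=2^U,2^{U-1},\dots,2$.  At each application after the first, the first
rung is $(2l,4l+3)$.  So each application raises the index of the base
by at most $5l+4\leq7l$.  This index therefore never exceeds $3i/4$,
while $s-l-1\geq0.97i$ throughout.  Thus the hypotheses always hold, and
we end with a ladder for $i$, which we push forward to $R=X_b$.

The rung introduced with $l=2^u$ ends with first entry
$2^u-u+1>2^{u-1}$ and second entry at most $2^{u+2}$.  The last rung has
second entry at most $3i/4<150\cdot2^U$.  So the required inequalities
will hold once we add the rung $(0,0)$.

To add it, we check that
$\pi_{a_i}(R\wedge S/J_i^2)\to\pi_{a_i}(R/I_h\wedge S/J_i^2)$ is onto.
For every $h$, including $h=0$, there is an exact sequence
\[
\pi_{a_i+1}(R/I_h\wedge X_i\wedge\overline{X_i})\to
\pi_{a_i}(R/I_h\wedge S/J_i^2)\to\pi_{a_i}(R/I_h\wedge X_i)\to0,
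\]
since $X_i$ agrees with $MU$ below dimension $a_i$.  For the same
reason, the left group is a quotient of the one for $h=0$, and the right
group is generated by $1\wedge\chi_i$.
\end{proof}

\section{Blocks and the proof of Theorem~\ref{thm-main}}\label{sec-proof}

We now apply Proposition~\ref{prop-step} to the ladders of
Proposition~\ref{prop-ladder}.  Recall that $g\colon G\to S$ is zero in
homology, and that $G$ is connective and finite of dimension at most
$d$.  Fix $k\geq1$ and $n\leq p^k$, and put
\[
A=k(d+4),\qquad B_0=p^{301},\qquad B=13B_0.
\]

\begin{proposition}\label{prop-block}
Suppose that $m>300$ and $b=\lceil3m/4\rceil$, or that $b=m-1$.  Then
$(G\wedge J_m)^{AB^m}$ dies in $\tau_{\leq n}X_b$.
\end{proposition}

\begin{proof}
Put $R=X_b$.  We show by induction on $j\leq m$ that
$(G\wedge J_j)^{AB^j}$ dies in $\tau_{\leq n}R$.  This is clear for
$j\leq b$.  Suppose that it holds for $j\leq i$, where $b\leq i<m$, and
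take a ladder for $i$ over $R$ as in Proposition~\ref{prop-ladder}.

Define $\cE$ using $s_r=i-d_r$ and
$\omega_r=2p^{h_{r+1}}\leq B_0^{d_r+1}$.  In the tower
\eqref{eqn-tower} we have $Y_0=S^{a_i}$.  Filter $Y=Y_{q+1}$ by the
fibers of the maps $Y\to Y_r$, indexed in the same way as $\cE$.  Then
$Y$ satisfies $(*)$, and taking fibers in \eqref{eqn-tower} gives a
filtered map $Y\to R\wedge\cE$.  The group $\pi_{a_i}(R\wedge X_i)$ is
cyclic of order $p$ on $1\wedge\chi_i$.  The image of $\xi_0$ in it is
nonzero, because it multiplies out to a generator of
$\pi_{a_i}(X_i/I_{h_{q+1}})$.  So Proposition~\ref{prop-step} applies.

Take $M_r=AB^{i-d_r}$.  The $d_r$ are distinct, so $M_r^*\leq2M_r$ and
\[
D\leq2AB^i\sum_{j\geq0}B_0^{j+1}B^{-j}\leq4B_0AB^i.
\]
Thus $3D+A\leq AB^{i+1}$, and $G^k\wedge J_{i+1}^{AB^{i+1}}$ dies in
$\tau_{\leq n}(R\wedge\bigwedge_rS/J_{s_r}^{M_r})$.

By induction, $g^{M_r}$ extends to a map
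$G^{M_r}\wedge S/J_{s_r}^{M_r}\to\tau_{\leq n}R$.  Multiplying these
maps in the ring $\tau_{\leq n}R$ extends $g^{M_0^*}$ to a map
\[
G^{M_0^*}\wedge\tau_{\leq n}\Bigl(R\wedge\bigwedge_rS/J_{s_r}^{M_r}\Bigr)
\longrightarrow\tau_{\leq n}R.
\]
So $G^{k+M_0^*}\wedge J_{i+1}^{AB^{i+1}}$ dies in $\tau_{\leq n}R$.
Since $k+M_0^*\leq AB^{i+1}$, this completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
Below, $C_1,C_2,\dots$ are constants depending only on $p$.

(ii) We may assume that $W$ is the $d$--skeleton of the fiber of
$S\to MU$, and we take $g=f$.  Put $m=\lceil\log_pd\rceil$.  Then
$d<a_m$, so $f$ factors through $J_m$.

Define $m=m_0>m_1>\dots>m_u=0$ by putting $m_{j+1}=\lceil3m_j/4\rceil$
if $m_j>300$, and $m_{j+1}=m_j-1$ otherwise.  Then
$u\leq C_1\log(m+1)$ and $\sum m_j\leq C_1m$.  By
Proposition~\ref{prop-block}, the map
$(G\wedge J_{m_j})^{AB^{m_j}+1}\to S$ factors on its $n$--skeleton
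through $G\wedge J_{m_{j+1}}$.  Such factorizations can be composed, and
since all the spectra are connective, they can be smashed together.  The
map $J_0\to S$ is null by (X1).  So $(G\wedge J_m)^K\to S$ is null on
its $n$--skeleton, where
\[
K=\prod_{j<u}(AB^{m_j}+1)\leq\bigl(2k(d+4)\bigr)^{C_1\log(m+1)}B^{C_1m}.
\]
It follows that $f^{2K}$ is null provided that $2Kd\leq n$.  This holds
for $n=p^k$ and $k=C_2m^2$, with $C_2$ a large integer.  For this choice
$2K\leq d^{C_3\log\log d}$.

(i) We first recall J.~Smith's construction of a finite spectrum with a
vanishing line, keeping track of its dimension; see
\cite[Appendix C]{Orange} and \cite{HS}.  Let $j=\lceil\log_pd\rceil$,
$m=p^{j+2}$ and $K=(p-1)\binom{m+1}{2}$.  There is an idempotent
$e\in\Z_{(p)}[\Sigma_K]$ so that for an evenly graded $\F_p$--vector
space $V$, the space $eV^{\otimes K}$ is nonzero exactly when
$\dim V\geq m$.  Let $L$ be the summand $e(\C P^m)^K$, desuspended so
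that its bottom cells have dimension zero.  It is nonzero, its cells are
even, and its dimension is at most $2mK\leq C_4d^3$.

Let $P(j)$ be the algebra generated by the reduced powers
$P^1,\dots,P^{p^j}$.  It contains the Milnor elements $P_t^s$ with
$s+t\leq j+1$.  For such an element with $s<t$, the class
$x^{p^{s+1}-1}$ generates a free summand of $\widetilde H^*\C P^m$ over
the Hopf algebra generated by $P_t^0,\dots,P_t^s$.  The $K$th tensor
power of a complement is killed by $e$, so $H^*L$ is free over this Hopf
algebra.  Hence $H^*L$ has no $P_t^s$--homology, and so it is free over
$P(j)$ \cite{MW}.  The quotient of the algebra of all reduced powers by
$P(j)$ vanishes in positive degrees below $2(p-1)p^{j+1}$, which exceeds
$d$.  By change of rings and the algebraic Novikov spectral sequence,
for every connective $X$ we have
\begin{equation}\label{eqn-line}
E_2^{s,t}(L\wedge X)=0\qquad\text{when } s>(t-s)/d.
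\end{equation}

Let $f\colon W\to S$ be the fiber of the inclusion of a bottom cell in
$L$.  It dies in $MU$ because $L$ has even cells.  By (ii), $f^N$ is
null for some $N\leq d^{C_5\log\log d}$.  So $X$ is a retract of
$X\wedge S/W^N$, which has a filtration with quotients
$L\wedge W^u\wedge X$ for $0\leq u<N$.  The spectrum $W^u$ is
$(-u)$--connective.  By \eqref{eqn-line} and \cite[Lemma 3.3(b)]{HPS},
in the Adams--Novikov tower of each quotient the map
$\pi_nF_{s+1}\to\pi_nF_s$ is zero when $s\geq n/d+N+1$.  As in the proof
of \cite[Lemma 2.1]{HPS}, the map $\pi_nF_{s+N}X\to\pi_nF_sX$ is then
zero in the same range.  By \cite[Lemma 3.3(a)]{HPS}, we get
$E_{N+1}^{s,t}(X)=0$ when $s\geq(t-s)/d+2N+1$.  So we may take $r=2N+1$.

(iii) By (i), we have $g_{BP}(n)\leq n/d+d^{C\log\log d}$ for all
$d\geq3$.  Take $d=\lceil n^{1/(3C\log\log n)}\rceil$.  For large $n$
the second term is at most $n^{1/2}$, and the claim follows with
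$c=1/(4C)$.
\end{proof}

\end{document}
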